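\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\bP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cS}{\mathcal S}
\newcommand{\cA}{\mathcal A}
\newcommand{\h}{\mathfrak h}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}

\begin{document}

\title{A classification of 4-dimensional symplectic contractions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give an explicit list which contains, up to local analytic isomorphism, every 4-dimensional singularity with a projective symplectic resolution. The singularities with a Hamiltonian $\C^*$ action are described by data in an ADE root system, and we determine exactly which data occur. Each of the others is the affinization of the cotangent bundle of a del Pezzo surface with an orbifold structure, and belongs to one of ten explicit families.
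\end{abstract}

\maketitle

\section{Introduction}

A \emph{local symplectic contraction} is a projective birational morphism $\pi:X\to Y$ of complex algebraic varieties, where $X$ is smooth with a symplectic form $\omega$ and $Y$ is normal and affine. For surfaces, the germs of $Y$ are the Du Val singularities. The purpose of this paper is to list the germs which can appear when $\dim X=4$.

Wierzba \cite{W} described these maps in codimension 2. Wierzba and Wi\'sniewski \cite{WW} proved that a small 4-dimensional contraction is locally that of $T^*\bP^2$; see \cite{LL} for isolated singularities in higher dimension. Andreatta and Wi\'sniewski \cite{AW} studied the divisorial case. They showed that the resolutions of a given $Y$ are connected by Mukai flops and that the exceptional divisors are governed by a Cartan matrix. The singularities themselves have been studied within special classes: linear quotients \cite{BST}, hypersurfaces \cite{Y}, toric hyperk\"ahler varieties \cite{N3} and, closest to our subject, 4-dimensional quiver varieties, which were classified by Lewis and Shlykov \cite{LS}. Here we make no assumption on the origin of $Y$.

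In Section \ref{prel} we replace the germ by a cone, using the solution of Kaledin's conjecture \cite{NO,XZ,O}. In Section \ref{ham} we classify the cones with a Hamiltonian $\C^*$ action by reducing them to surfaces. In Section \ref{two} we prove that on every other cone the symplectic form has weight one. This is an analogue of the theorem of Bala and Carter that distinguished nilpotent elements are even. In Section \ref{one} we recover a cone of weight one from an orbifold surface. In Section \ref{enum} we use the Cartan matrix of \cite{W,AW} to list these surfaces.

The statement needs two constructions. Let $R$ be an irreducible simply laced root system, possibly empty, with Cartan space $\h$. The corresponding Du Val singularity deforms over $\h$, and the weight lattice is the Picard group of the simultaneous resolution of this family \cite{Sl}. Let $R_0\subset R$ be a Levi subsystem with components of type $A$. Let $\tilde\eta$ be a weight which generates the group (weights)/(roots) of each component of $R_0$, and let $\eta$ be its orthogonal projection to $R_0^\perp$. Pulling the family back by $t\mapsto t\eta$ gives a threefold $S_\eta$, on which $\tilde\eta$ defines a Weil divisor class $L$. For $m\ge0$ put
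\begin{equation}\label{defA}
Y(R,R_0,\eta,m)=\Spec\Big(\bigoplus_{k\ge0}H^0(S_\eta,kL)\oplus\bigoplus_{k>0}t^{mk}H^0(S_\eta,-kL)\Big).
\end{equation}
For the data below, $R_0$ and $\eta$ determine $L$. In types $A$ and $D$ we write $\eta$ in the usual coordinates. The symbol $[x]_k$ denotes a \emph{block} of $k$ coordinates equal to $x$, which contributes a summand $A_{k-1}$ to $R_0$.

Next, let $F$ be a smooth projective surface. An orbifold structure $\Delta$ assigns to each irreducible curve $C\subset F$ a multiplicity $m_C\geq1$, with $m_C=1$ for almost all $C$. Define $Y(F,\Delta)$ as the spectrum of the ring of functions on $T^*F$ which, at the generic point of every curve $C=\{x=0\}$, belong to
\begin{equation}\label{defB}
\cO_F[\,p_y,\ xp_x,\ x^{m_C-1}p_x^{m_C}\,].
\end{equation}
Here $x,y$ are local coordinates and $p_x,p_y$ are the momenta. A \emph{plane cycle} $Z$ is a sum of distinct points and irreducible curves of $\bP^2$ with positive integer coefficients. Blow up its points. Give multiplicity $n$ to the exceptional curve over a point of coefficient $n$, and multiplicity $n+1$ to a curve of coefficient $n$. We denote the resulting variety $Y(F,\Delta)$ by $Y(Z)$.

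\begin{theorem}\label{main}
Let $X\to Y$ be a 4-dimensional local symplectic contraction. The germ of $Y$ at any point is analytically isomorphic to the vertex of a cone from one of the two lists below. Every cone in List A has a projective symplectic resolution.

\smallskip\noindent
{\bf List A.} The cones $Y(R,R_0,\eta,m)$, where $m=0$ except in {\rm(A1)}.
\begin{itemize}
\item[(A1)] $R_0=\emptyset$, and either $\eta$ is minuscule and $m\ge0$, or $\eta=0$ and $m\ge1$.
\item[(A2)] $R$ is of type $A$ and $\eta=([c_1/k_1]_{k_1},\dots,[c_s/k_s]_{k_s})$, with $\gcd(c_i,k_i)=1$ and $|c_ik_j-c_jk_i|\le1$.
\item[(A3)] $R$ is of type $D$ and $\eta\ne0$ is one of
$$([\tfrac12]_2,0,\dots,0),\qquad([0]_2,\dots,[0]_2,\tfrac12,\dots,\tfrac12),\qquad([0]_2,\dots,[0]_2,[\tfrac16]_3).$$
\item[(A4)] $R=E_6$ or $E_7$, $R_0=A_1$, and $\eta$ is the first fundamental weight of the subsystem $A_5$, respectively $D_6$, orthogonal to $R_0$.
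\item[(A5)] $R=E_n$ with $n=6,7$, $R_0=D_2\subset D_{n-1}$, and $2\eta$ is the fundamental weight orthogonal to $D_{n-1}$.
\item[(A6)] $R=E_6\supset3A_2$, $R_0=A_2+A_1$, and $\eta=([0]_3;\,[\frac16]_2,-\frac13;\,0,0,0)$.
\end{itemize}

\noindent
{\bf List B.} The cones $Y(F,\Delta)$ and $Y(Z)$ given as follows. The letter $Q$ denotes a smooth conic, and $T,T',T_i$ denote distinct tangents to $Q$.
\begin{itemize}
\item[(B1)] Products of two Du Val singularities of type $D$ or $E$.
\item[(B2)] $F=\bP^1\times\bP^1$. Either the diagonal has multiplicity $2$ and the fibres $x=0$, $x=\infty$, $y=1$ have multiplicities $(2,2,m)$, $(2,3,2)$ or $(2,3,3)$; or the curve $x=y^2$ has multiplicity $2$ and the fibres $x=1$, $y=1$ have multiplicities $(m,1)$ or $(1,2)$. Here $m\ge2$.
\item[(B3)] $F$ is the quintic del Pezzo surface and $\Delta$ is supported on its lines. Let $E_{ij}$ be the line which is a section of the $i$-th and the $j$-th of the five conic bundles. The edges $ij$ with $m_{E_{ij}}>1$ form disjoint paths. The multiplicities along each path are $(m)$, $(2,2)$, $(2,3)$, $(2,4)$, $(2,2,2)$, $(2,2,3)$, $(2,2,2,2)$ or $(2,2,2,3)$.
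\item[(B4)] $Z=p_1+p_2+np_3+al_1+l_2$, where $l_1\ni p_3$ and $l_2\ni p_1$ are lines and the configuration is otherwise general. Here $(a,n)$ is $(1,n)$, $(2,1)$, $(2,2)$ or $(3,1)$.
\item[(B5)] $Z=Q+n_1T_1+n_2T_2+n_3T_3$ with $\sum1/(n_i+1)>1$.
\item[(B6)] $Z=Q+ip+jl+kT$, where $l$ is a secant and $p=l\cap T\notin Q$. Here $i,k\ge0$, $i+k>0$, $j\geq1$, and $(j,k)$ is $(j,0)$, $(1,k)$ or $(2,1)$.
\item[(B7)] $Z=Q+p+T'+kT$, where $p\in T\setminus(Q\cup T')$ and $k\ge0$.
\item[(B8)] $Z=Q+p+T+q$, where $p\in T\setminus Q$ and $q\in Q\setminus T$.
\item[(B9)] $Z=N+kp$, where $N$ is a nodal cubic, $p$ is its node and $k\ge0$.
\item[(B10)] $Z=K+kp$, where $K$ is a cuspidal cubic, $p\in K$ is neither the cusp nor the flex, and $k=1,2$.
\end{itemize}
\end{theorem}

No entry has moduli, but different entries may give isomorphic cones. We do not prove that every cone in List B has a symplectic resolution, so some entries of that list might be superfluous; see \ref{remarks}.

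\section{Notation and preliminaries}\label{prel}

\subsection{Conical contractions}
From now on $\dim X=4$, and a \emph{resolution} is a projective symplectic resolution. We use the following standard facts \cite{W,K1,AW}. The groups $H^i(X,\cO)$ vanish for $i>0$. Outside a finite set, $Y$ is locally the product of $\C^2$ and a Du Val singularity. The classes of the exceptional divisors are independent in $H^2(X,\Q)$.

We call $Y$ \emph{conical} if $\cO(Y)$ is graded in non-negative degrees, $\cO(Y)_0=\C$, and $\omega$ is homogeneous of some weight $\ell>0$. The $\C^*$ action then lifts to $X$, and $X$ has no odd rational cohomology. If two homogeneous functions of positive degree have Poisson bracket $1$, their flows split off a factor $\C^2$.

\begin{proposition}\label{cone}
Every germ of $Y$ is isomorphic to the vertex of a conical variety with a resolution, again denoted by $Y$, for which one of the following holds.
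\begin{itemize}
\item[(a)] There is a nontrivial $\C^*$ action preserving $\omega$ and the grading.
\item[(b)] The conical action is effective, $\ell\in\{1,2\}$ and $\cO(Y)_\ell=0$.
\end{itemize}
\end{proposition}

\begin{proof}
By \cite[Cor.~1.3]{O}, which builds on \cite{NO,XZ}, the germ is the vertex of a K-polystable conical symplectic variety whose Ricci-flat cone metric is hyperk\"ahler. The form $\omega$ has weight 2 for the Reeb field. A resolution of the germ is $\Proj\bigoplus\cO(kD)$ for a Weil divisor $D$. The class group of a graded rational singularity does not change under completion \cite{F}, so the cone also has a resolution.

Suppose that (a) fails. Then the Reeb field generates an effective $\C^*$ action, of some weight $\ell$. No nontrivial element fixes a divisor, since in dimension 4 a reflection cannot rescale a symplectic form. Thus $\Proj\cO(Y)$ is a K-polystable Fano threefold with quotient singularities. Its K\"ahler--Einstein metric is an orbifold metric \cite{LT}, so the link is a compact 3-Sasakian orbifold. The three Reeb fields therefore integrate to an action of $SU(2)$, cf.~\cite[\S6.4]{NO}. Hence $\ell\le2$.

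By \cite{ABHX}, the group $G$ of graded automorphisms of $Y$ is reductive. It acts on the vector space of closed 2-forms of weight $\ell$. All these forms are exact, so by Moser's argument the non-degenerate ones form a single orbit. This orbit is the complement of the quadric $\beta^2/\omega^2=0$, so it is affine. By Matsushima's criterion the stabilizer of $\omega$ is reductive. It contains no torus, so it is finite. Its Lie algebra contains $\cO(Y)_\ell$, which is therefore zero.
\end{proof}

\subsection{Essential curves}
A \emph{chart} of $Y$ is a smooth symplectic 4-fold $M$ with a birational morphism $M\to Y$ preserving the forms. Following \cite{AW}, we call an irreducible family of curves \emph{essential} if its members are contracted in $Y$ and sweep out a divisor. For distinct essential families $\alpha,\beta$ on $X$, let $a_{\alpha\beta}$ be the number of members of $\beta$ meeting a general member of $\alpha$. Join $\alpha$ and $\beta$ by a bond of multiplicity $a_{\alpha\beta}a_{\beta\alpha}$. We call the result the \emph{diagram} of $Y$.

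\begin{lemma}\label{dynkin}
Let $M$ be a chart of $Y$.
\begin{itemize}
\item[(a)] The diagram of $Y$ is a disjoint union of Dynkin diagrams.
\item[(b)] The map $M\dashrightarrow X$ is an open embedding at the generic point of each divisor, and over the generic point of each singular surface of $Y$. In particular, essential families and bonds which are visible on $M$ belong to the diagram.
\item[(c)] The ring $\cO(M)$ is finitely generated, and $\Spec\cO(M)$ has a resolution.
\end{itemize}
\end{lemma}

\begin{proof}
General essential curves are components of ADE trees, and the diagram is obtained by folding these trees by the monodromy. This is (a); see \cite[1.3]{W} and \cite[Thm.~4.1]{AW}.

Divisors of $M$ have discrepancy zero over $Y$, so they appear on $X$. Over the generic point of a singular surface, $M\dashrightarrow X$ is a map of regular surfaces. Blowing up $M$ creates only curves of positive discrepancy, and these are contracted in $X$. So the map is a morphism there. It is \'etale because it preserves $\omega$. This proves (b).

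Hence $\cO(M)=\cO(X\setminus D)$ for a divisor $D$. The spectrum of this ring is an affine open subset of $\Proj\bigoplus H^0(X,kD)$. Since $X$ is a Mori Dream Space over $Y$ with smooth small modifications \cite[Thm.~3.2]{AW}, this $\Proj$ is dominated by a resolution of $Y$.
\end{proof}

We will use (a) as follows. There are no cycles and no nodes with four neighbours. A component has at most one branch node. A component with a multiple bond is a chain with only one such bond. A double bond lies at an end of the chain unless the chain is $F_4$, and a triple bond occurs only in $G_2$.

\subsection{Boundary divisors}\label{boundary}
Let $Y$ be conical and let $\cX\to B=H^2(X,\C)$ be the universal Poisson deformation of $X$. We recall its properties from \cite{N1,N2}. It is $\C^*$-equivariant, and the linear functions on $B$ have degree $\ell$. The map $\cX\to\Spec\cO(\cX)$ is projective and small, and the general fibre $X_\lambda$ is affine. Every projective small $\Q$-factorialization of $\Spec\cO(\cX)$ is again the universal deformation of a resolution of $Y$. We call these the \emph{models} of $\cX$.

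\begin{lemma}[Deleting a divisor]\label{delete}
Let $\cD\subset\cX$ be an effective invariant divisor which does not contain $X$. There is a model $\cX'\supset\cX\setminus\cD$ on which $\cD$ is nef. The variety $\cU=\cX'\setminus\cD$ is projective over $\Spec\cO(\cX\setminus\cD)$. Its central fibre $U$ is a resolution of $\Spec\cO(U)$, and $\cO(\cU)\to\cO(U)$ is surjective. Every model of $\cU$ extends to a model of $\cX$.
\end{lemma}

\begin{proof}
Run the $\cD$-MMP \cite{BCHM}. It flops only curves contained in $\cD$. At the end $\cD$ is the pull-back of an ample divisor, whose complement is affine. Grauert--Riemenschneider vanishing gives $H^i(\cU,\cO)=0$ for $i>0$, so $\cO(\cU)$ commutes with base change. The last claim follows by running an MMP over the ample model of $\cD$.
\end{proof}

We apply the Bia\l ynicki-Birula decomposition to $\cX$, and to $\cU$ when $\cO(\cU)$ has no negative degrees. The \emph{index} of a fixed component is the number of its negative weights. There is one component $\Sigma$ of index zero, the \emph{source}. Its attracting sets $X^0\subset X$ and $\cX^0\subset\cX$ are open. The components $F_i$ of index one correspond to the divisors $\cD_i$ in $\cX\setminus\cX^0$, which are the closures of their attracting sets. We call the $\cD_i$ the \emph{boundary divisors}.

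For a set $I$ of boundary divisors, delete all the others. This gives $\cX_I\supset\cX^0$ and a conical contraction $X_I\to Y_I$ with $b_2(X_I)=b_2(\Sigma)+|I|$. Inside $\cO(X^0)$ we have
\begin{equation}\label{inter}
\cO(Y_I)_k=\bigcap_{i\in I}\cO(Y_i)_k\qquad\text{for }k\le\ell .
\end{equation}
Indeed, an element of the right-hand side lifts to each $\cX_i$. For degree reasons, two lifts to $\cX^0$ differ at most by a linear function on $B$. So any lift is regular along all $\cD_i$ with $i\in I$.

\section{Hamiltonian actions}\label{ham}

In this section $T=\C^*$ acts effectively on a conical $Y$, preserving $\omega$ and the grading. The passage to the reduction and back follows ideas of \cite{K2,N3}. Formula \eqref{defA} is the usual presentation of a $\C^*$-variety, cf.~\cite{AH}.

\subsection{The reduced surface}
The group $T$ acts on the fibres of $\cX\to B$ with a homogeneous moment map $t$. Let $\cS=\Spec\cO(\cX)^T$, and let $\cS'$ be the GIT quotient of $\cX$ for a general linearization of an ample bundle. Both map to $B\times\C$ by $(\lambda,t)$. Semistable points have finite stabilizers, so $\cS'$ is a locally trivial family of symplectic surfaces with singularities of type $A$.

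The normal weights of a $T$-fixed component come in opposite pairs. Hence a general orbit is closed, and $\cS'\to\cS$ is projective and birational. Both spaces have rational singularities, so $H^i(\cS',\cO)=0$ for $i>0$. Therefore $\cS$ is flat over $B\times\C$, and its fibres are the affinizations of those of $\cS'$. In particular the central fibre $S$ is a graded Du Val singularity. Let $R$ be its root system.

The minimal resolution of $\cS'$ is a simultaneous resolution of $\cS$. Thus $\cS$ is induced by a period map $\varphi:B\times\C\to\h$, which is linear by homogeneity. Write $\varphi(\lambda,t)=\varphi(\lambda)+t\eta$. The singular points of the fibre $S_{\lambda,t}$ correspond to the components of the system of roots vanishing at $\varphi(\lambda,t)$.

Let $R_0$ be the system of roots vanishing on the whole image of $\varphi$. It describes the singularities of $\cS'$. The sheaf of functions of $T$-weight one generates the local class groups of $\cS'$. It is represented by a weight $\tilde\eta$, whose projection to $R_0^\perp$ is $\eta$ by the Duistermaat--Heckman formula. So $(R,R_0,\tilde\eta)$ is as in the introduction.

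\begin{lemma}\label{star}
The following condition holds.
\begin{itemize}
\item[$(*)$] Let $\alpha$ be a root with $\alpha(\eta)\ne0$. Then the component of $R\cap(\Q R_0+\Q\alpha)$ containing $\alpha$ is $A_{a+b-1}$ and meets $R_0$ in $A_{a-1}+A_{b-1}$, where $\gcd(a,b)=1$ and $\alpha(\eta)=\pm1/ab$.
\end{itemize}
If $T$ fixes a surface in $X$, then $R_0=\emptyset$. Otherwise $\eta\neq0$.
\end{lemma}

\begin{proof}
Take $\lambda$ general and apply the slice theorem to the smooth affine variety $X_\lambda$. A closed orbit with finite stabilizer gives a singularity of $S_{\lambda,t}$ which is constant in $t$. A fixed surface has normal weights $\pm1$ and maps isomorphically onto some $S_{\lambda,t}$, so in this case $R_0=\emptyset$.

At an isolated fixed point the weights are $\pm a,\pm b$, with $a,b$ coprime. In Darboux coordinates $t-t_0=ax_1y_1+bx_2y_2$. The invariants $\xi=x_1^by_2^a$, $\zeta=y_1^bx_2^a$ and $z=x_1y_1/b$ satisfy $\{z,\xi\}=\pm\xi$ and
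\begin{equation}\label{local}
\xi\zeta=\mathrm{const}\cdot z^b\Big(z-\frac{t-t_0}{ab}\Big)^a .
\end{equation}
This is an $A_{a+b-1}$ point which splits into $A_{a-1}+A_{b-1}$, with vanishing period $(t-t_0)/ab$. A root with $\alpha(\eta)\ne0$ vanishes for exactly one value of $t$, so it belongs to such a point. Finally, $\cX^T$ is non-empty and smooth over $B$. So if no surface is fixed, there is a point \eqref{local} and $\eta\ne0$.
\end{proof}

\begin{proposition}
We have $Y\simeq Y(R,R_0,\eta,m)$, where $m>0$ exactly when $T$ fixes a surface.
\end{proposition}

\begin{proof}
The quotient of $Y$ is $S_\eta$. No divisor of $Y$ has a nontrivial generic stabilizer. The attracting and repelling sets of an isolated fixed point have dimension 2, and those of a fixed surface dominate $S$. Hence no divisor of $Y$ maps to codimension 2 in $S_\eta$. Moreover $Y\to S_\eta$ is a $T$-bundle in codimension 1, except over $S$ when there is a fixed surface. In that case, at a general fixed point $Y$ is the product of $\C^2$ and a Du Val point with a Hamiltonian $T$ action, that is $\xi\zeta=t^m$. Formula \eqref{defA} follows by normality.
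\end{proof}

The class $L$ is determined by $R_0$ and $\eta$. Indeed, two choices of $\tilde\eta$ differ by a weight $\nu\in\Q R_0$. If $R_0\ne\emptyset$, the roots with $\alpha(\eta)\ne0$ span $\h$, so each component of $R_0$ lies in some $A_{a+b-1}$ as in $(*)$. There $\nu$ has coordinates in a coset $c+\Z$, with sum zero on both blocks. Thus $ac,bc\in\Z$, so $c\in\Z$ and $\nu\in\Z R_0$.

\subsection{Root data}

\begin{proposition}
Up to automorphisms of $R$, the data with $\eta\ne0$ satisfying $(*)$ are those in List A.
\end{proposition}

\begin{proof}
If $R_0=\emptyset$, then $(*)$ says that $\eta$ is minuscule. In type $A$ it is the condition in (A2). For the other cases, call a root $\alpha$ \emph{bad} if the span of $R_0$ and $\alpha$ contains a $D_4$, or if $\alpha$ is non-orthogonal to two components $A_{a-1},A_{b-1}$ of $R_0$ with $\gcd(a,b)>1$. Bad roots vanish on $\eta$.

We also need a remark on $D_N$. If $\eta$ is zero on a block of size $k$, the class of $\tilde\eta$ in $\Z/k$ is $0$ or $k/2$, according as $\tilde\eta$ has integral or half-integral coordinates. This class is a generator. So zero blocks have size 1 in the first case and size 2 in the second.

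\emph{Type $D_N$, $N\geq 4$.} If $R_0$ contains a coordinate subsystem $D_2$ or $D_3$, the bad roots span $\h$. So $R_0$ consists of blocks $[x_i]_{k_i}$, and we may take $x_i\ge0$. By $(*)$, we have $x_i\pm x_j\in\{0,\pm1/k_ik_j\}$, and a non-zero block of size at least 2 is $[\frac12]_2$ or $[\frac16]_3$. Two non-zero blocks must have $x_i=x_j=1/2k_ik_j$. Since $k_ix_i$ and $k_jx_j$ lie in $\frac12\Z$, this forces $k_i=k_j=1$. If there is only one non-zero block $[x]_k$, comparison with a zero block gives $x=1/k$ in the integral case and $x=1/2k$ in the other. We obtain (A3).

\emph{Type $E_n$.} Suppose first that $R_0$ contains $A_3$ or has two components $A_1$. After conjugation these form $D_r\subset D_{n-1}$, with $r=3$ or $r=2$. The bad roots in $D_{n-1}$ span it. So $\eta$ is a multiple of the fundamental weight $\varpi\perp D_{n-1}$, and $R_0\subset D_{n-1}$. For $n=8$ the roots with $\alpha(\varpi)=2$ form the vector representation of $D_7$, and some of them are bad. So $n\le7$.

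If $r=3$, then $\tilde\eta$ is half-integral on $D_{n-1}$ and the other blocks have size 2. This forces $n=6$ and $R_0=A_3+A_1$, and then some roots with $\alpha(\varpi)=1$ are bad. If $r=2$, then $\tilde\eta$ is integral on $D_{n-1}$, so $R_0=D_2$. Now $(*)$ gives (A5).

Suppose next that $R_0$ has a component $A_2$. Decompose the Lie algebra as
$$\mathfrak{sl}_3\oplus\mathfrak m\oplus(\C^3\otimes J)\oplus(\C^3\otimes J)^*,$$
where $\mathfrak m$ has type $2A_2$, $A_5$, $E_6$ and $\dim J=9,15,27$. The weights of $J$ which are non-orthogonal to a given $A_2\subset\mathfrak m$ span the Cartan space of $\mathfrak m$. So $R_0$ has no second $A_2$, and it is $A_2$ or $A_2+A_1$.

By $(*)$, $|\eta|\le\frac13$ on the weights of $J$. Every root of $\mathfrak m$ is a difference of two such weights, so it cannot take the value $\pm1$. Hence the roots orthogonal to $R_0$ vanish on $\eta$. This leaves $R_0=A_2+A_1$ with $n=6$ or $7$. For $n=7$ we get $\pm\eta=(\frac13,\frac13,-\frac16,-\frac16,-\frac16,-\frac16)$, which takes the value $\frac23$ on $J=\Lambda^2\C^6$. For $n=6$ we get (A6).

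Finally let $R_0=A_1$. The Lie algebra is $\mathfrak{sl}_2\oplus\mathfrak m\oplus(\C^2\otimes V)$, where $\mathfrak m$ has type $A_5$, $D_6$, $E_7$ and $\dim V=20,32,56$. Condition $(*)$ says that $\eta$ is minuscule for $\mathfrak m$, with values in $\{0,\pm\frac12\}$ on $V$. Up to sign, every minuscule weight other than those in (A4) takes the value $1$ or $\frac32$ on $V$.

The same computations show that the listed data satisfy $(*)$. In each case a weight $\tilde\eta$ is obtained by adding to $\eta$ a suitable fundamental weight of each component of $R_0$.
\end{proof}

\subsection{Existence}

\begin{proposition}
Every variety $Y$ in List A is conical and has a resolution.
\end{proposition}

\begin{proof}
Let $B=R_0^\perp\times\C^m$, with coordinates $(\lambda,t_1,\dots,t_m)$. Let $\cS\to B\times\C$ be induced by $\lambda+t\eta$. Define $\cY\to B$ by \eqref{defA}, with $\cS$ in place of $S_\eta$ and $g=\prod(t-t_j)$ in place of $t^m$.

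Choose Weyl chambers for which $R_0$ is standard and $\eta$, respectively $-\eta$, is dominant. Contract the curves of $R_0$ in the two simultaneous resolutions. This gives small modifications $\cS_\pm\to\cS$, locally trivial over $B\times\C$, on which $\pm L$ is nef. By base point freeness and Kawamata--Viehweg vanishing, $\cY$ is of finite type and flat over $B$, and its fibres can be computed on those of $\cS_\pm$. A divisor contracted in such a fibre is swept out by $L$-trivial curves. So the central fibre of $\cY$ is $Y$.

Kaledin's inversion of Hamiltonian reduction \cite{K2} gives a fibrewise symplectic form, with moment map $t$, on the $\C^*$-bundle of an integral multiple of $\eta$. The form pulls back to the bundle of $L$ and extends over $\xi\zeta=g$. Thus $\cY$ is a Poisson deformation of $Y$.

A general fibre of $\cY$ is smooth. Indeed, $L$ generates the local class group along each curve of $A_{k-1}$ singularities. By $(*)$ the other singular points of the base threefold have the form \eqref{local}. There the class group is $\Z$, and $L$ is a generator because $\alpha(\eta)=\pm1/ab$. So we recover the smooth local models in the proof of Lemma \ref{star}.

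The grading of $S$ and the action of $T$ give a 2-torus acting on $Y$, whose only closed orbit is a point. Hence $Y$ has a positive grading, and $\omega$ has the same positive weight as $t$. Apply \eqref{defA} relatively to the central fibres of $\cS_\pm\to B$. Over a neighbourhood of any point of $Y$ other than the vertex, one of the two results is a proper crepant modification with only $A_{m-1}$ singularities. So $Y$ is canonical off the vertex. It is canonical at the vertex too, because $\omega^2$ has positive weight. Thus $Y$ is a conical symplectic variety with a Poisson smoothing, and it has a resolution by \cite[Cor.~5.6]{N1}.
\end{proof}

\section{Actions of weight two}\label{two}

This section excludes $\ell=2$ in Proposition \ref{cone}(b).

\begin{theorem}\label{weight2}
If the conical action is effective and $\ell=2$, then $\cO(Y)_2\ne0$.
\end{theorem}

\subsection{Localization}
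The weights at a fixed point come in pairs $(w,2-w)$. The element $\sigma=-1\in\C^*$ acts nontrivially, so one pair is odd. Hence the fixed components are points or rational curves. A component of index one is either a point with weights $(-a,a+2,1,1)$, or a curve with weights $(-a,a+2,0,2)$ and $a$ odd. We say accordingly that $\cD_i$ has \emph{point type} or \emph{curve type}.

The type does not change when we pass to another model or delete other divisors. Indeed, the characteristic curves of $\cD_i\cap X_\lambda$ are the fibres of the two coordinates of degrees $(1,1)$ or $(0,2)$. So $\cD_i$ has curve type exactly when $\sigma$ preserves a general characteristic curve.

Put $h_k=\dim\cO(Y)_k$ and $\delta=h_2-2h_1$. Since $\cO_X$ has no higher cohomology, the holomorphic Lefschetz formula expresses $h_k$ as a sum over the fixed components. A component $F$ contributes the degree $k$ part of
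$$(-1)^{\operatorname{rk}N_-}\chi\big(F,\operatorname{Sym}N_+^*\otimes\operatorname{Sym}N_-\otimes\det N_-\big),$$
where $N_\pm$ are the positive and negative parts of its normal bundle. The non-zero contributions are as follows.
$$\begin{array}{l|c|c|c}
&h_1&h_2&\delta\\ \hline
\text{source, a point}&4&10&2\\
\text{source, a curve}&2&6&2\\
\text{index 1, a point with }a=1&-1&-3&-1\\
\text{index 1, a point with }a=2&0&-1&-1\\
\text{index 1, a curve with }a=1,\ \deg N_-=d&-d-1&-2d-1&1\\
\text{index 2, weights }(-1,-1,3,3)&0&1&1
\end{array}$$

Assume that $h_2(Y)=0$. Then also $h_1(Y)=\delta(Y)=0$. Let $I$ be the set of boundary divisors of point type. Starting from $X_I$, restore the other divisors one at a time. By Lemma \ref{delete}, each step adds one fixed curve of index one and some points of index two. If $c$ of these curves have $a=1$, then
\begin{equation}\label{count}
\delta(Y_I)+c\le0,
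\end{equation}
and $h_1$ changes only at those $c$ steps. If $\delta(Y_I)\ge0$, it follows that $c=0$ and $h_1(Y_I)=h_2(Y_I)=0$. So we reach a contradiction as soon as
\begin{equation}\label{goal}
h_2(Y_I)\ge\max\{1,\,2h_1(Y_I)\}.
\end{equation}

\subsection{The source of some model is a point}
Use this model, so that $X^0=\C^4$. We may assume $I\ne\emptyset$. Let $i\in I$. Since $Y_i\neq\C^4$, the table gives $h_1(Y_i)=3$ and $h_2(Y_i)\ge7$. Thus $\cO(Y_i)_1$ is the annihilator of a line $\C p_i$. The algebra $\cO(Y_i)_2\subset\mathfrak{sp}_4$ preserves this line, so it is the whole 7-dimensional stabilizer.

Splitting off $\C^2$, we are left with a birational map from a plane onto a singular surface. In suitable linear coordinates $u,v$ on the plane, $v$ and $uv$ are regular on the surface. So the map contracts the line $v=0$. In other words, the affine lines in $p_i^\perp$ parallel to $p_i$ form an essential family. Two such families meet if $\omega(p_i,p_j)\ne0$. By Lemma \ref{dynkin}, this relation on the distinct lines $\C p_i$ defines a forest.

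Colour the forest with two colours, using only one if it has no edges. The colour classes span isotropic subspaces $V_+,V_-$. Suppose that they share a non-zero vector $w$. Then they are distinct Lagrangian planes, and each $p_i\in V_+\setminus\C w$ is joined to each $p_j\in V_-\setminus\C w$. So one of these two sets consists of a single line, and we replace the corresponding plane by that line. Thus we may assume $V_+\cap V_-=0$.

Extend $V_\pm$ to complementary Lagrangian planes, and let $h\in\mathfrak{sp}_4$ act on them by $\pm1$. By \eqref{inter}, $h\in\cO(Y_I)_2$. It does not lie in $\operatorname{Sym}^2\cO(Y_I)_1$, whose elements kill all $p_i$. Hence $h_2\ge1+h_1(h_1+1)/2$ for $Y_I$, which gives \eqref{goal}.

\subsection{The source of every model is a curve}
The coordinates of degree one on $X^0$ form a bundle $\cO(e)\oplus\cO(-e)$ on $\Sigma=\bP^1$. As $h_1(Y_\emptyset)=2$, we have $e\in\{0,1\}$. Suppose that $e=1$. Then the extension of $\cO_\Sigma(-1)$ to $\cX_\emptyset$ has a 1-dimensional space of sections of lowest degree. On the model where this generator of the Picard group is ample, the source is again $\bP^1$ and there is no boundary divisor. There the same space has dimension 2, a contradiction.

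So $e=0$ and $X^0=T^*\bP^1\times\C^2$. We use coordinates $z,p,x,y$ of degrees $0,2,1,1$, and put $V=\langle x,y\rangle$. The zero sections of $T^*\bP^1$ form an essential family, which we call \emph{horizontal}.

Let $U_i$ be obtained from $X_i$ by deleting the fibre over a general point of $\Sigma$. It maps to $\Sigma$. Call $\cD_i$ \emph{vertical} if it lies over a point $b\in\Sigma$. Divisors of point type are vertical, because a function of degree zero is constant on the attracting set of a point. Near $F_i$ only the equation of $\cD_i$ has negative degree. Therefore
\begin{equation}\label{pole}
\text{the elements of $V$ have at most simple poles along }\cD_i .
\end{equation}

\emph{Step 1: vertical divisors.} Choose vertical divisors over some distinct points. Delete the original fibres over these points and all other boundary divisors. The result is conical with $b_2=1$, so it is again $T^*\bP^1\times\C^2$. It is a chart of $Y$, with its own space $V'\subset V\otimes\C(z)$ and its own horizontal family. Different spaces $V'$ give different horizontal families. Write $V_i$ for the space obtained by choosing $\cD_i$ alone.

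If $V_i=V$, then $X_i$ is the product of $\C^2$ and a surface which contains $T^*\bP^1$ and has one more fixed point. The cotangent fibre at $b$ is then contracted, which gives an essential family. The space $\cO(Y_i)_2$ is spanned by $\operatorname{Sym}^2V$ and the vector fields on $\bP^1$ vanishing at $b$. If moreover $i\in I$, we call $b$ a \emph{marked} point.

If $V_i\ne V$, the fibre over $b$ in the new chart differs from the old one. By Lemma \ref{dynkin}(b) it is the boundary divisor of $X_i$. So $\cO(Y_i)$ consists of the functions which are regular on both charts. Two divisors with $V_i\ne V$ cannot lie over distinct points. They would give four horizontal families on a variety with $b_2=3$.

So we may assume that all such divisors lie over $z=\infty$. By \eqref{pole}, $V_i=(1+zN_i)V$ with $\det(1+zN_i)=1$. Hence $N_i$ is nilpotent. Applying \eqref{pole} to the chart of $\cD_j$ gives $N_iN_j=0$. Thus, in a suitable basis,
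$$V_i=\langle x+c_izy,\ y\rangle\quad\text{for every vertical }\cD_i .$$

\emph{Step 2: $V_i\neq V$ for some $i\in I$.} There are two horizontal families, and both meet the essential family over each finite marked point. The diagram has no cycles, so there is at most one such point, say $z=0$. The action $(z,x,y)\mapsto(s^2z,sx,s^{-1}y)$ fixes $0$ and $\infty$ and preserves every $V_j$. By \eqref{inter}, its Hamiltonian and $y^2$ lie in $\cO(Y_I)_2$. Since $h_1(Y_I)=1$, we get \eqref{goal}.

\emph{Step 3: $V_i=V$ for all $i\in I$.} Each marked point gives a neighbour of the horizontal family, so there are $j\le3$ marked points. We have $h_1(Y_I)=2$ and $h_2(Y_I)=6-j$. Thus \eqref{goal} holds unless $j=3$, in which case $\delta(Y_I)=-1$.

Let $j=3$. We claim that $h_1(Y_i)\ge1$ for every boundary divisor. Granting this, \eqref{inter} shows that $h_1$ drops by at most one at each step. So $c\ge2$, contradicting \eqref{count}.

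For vertical divisors the claim follows from Step 1. Otherwise the curve $F_i\subset U_i$ dominates $\Sigma$. If its negative weight is not $-1$, then $x$ and $y$ are regular along $\cD_i$. If it is $-1$, let $\Gamma$ be the closure of the orbit in the negative direction at a general point of $F_i$. It is a complete curve on which $z$ is constant, and its other end lies on $\Sigma$.

Infinitely many of these curves are contracted to distinct points of $\Spec\cO(U_i)$. So $\Gamma$ belongs to an essential family of $U_i$, sweeping out a divisor $W$ which meets $X^0$. The curves of this family are the characteristic curves of $W$, and $z$ is constant on them. Therefore the equation of $W\cap X^0$ does not involve $p$. If it involved $z$, the horizontal family would have a fourth neighbour. So the equation is a constant linear form, say $y$. By \eqref{pole}, the polar part of $y$ along $\cD_i$ is given by a function on $F_i$. This function vanishes because $y|_\Gamma=0$. Hence $y\in\cO(Y_i)_1$. This proves the claim and Theorem \ref{weight2}.\qed

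\section{Actions of weight one}\label{one}

\subsection{The orbifold surface}
Let $\ell=1$. The source $\Sigma$ is then a surface and $X^0=T^*\Sigma$; this is well known, see e.g.~\cite{Z}. The components of index one are curves with weights $(-a,a+1,0,1)$. The surface $\Sigma$ is rational, being dominated by the log Fano threefold $\Proj\cO(Y)$.

\begin{proposition}\label{orbifold}
We have $Y=Y(F,\Delta)$, where $F$ is the source of a suitable model.
\end{proposition}

\begin{proof}
Choose a model whose source $F$ has the largest Picard number. Let $A$ be a general very ample divisor on $F$, and let $\cA$ be the closure of its preimage in $\cX^0$. Sections of $A$ extend to sections of $\cA$, and these have no base points on $\cX^0$. So the $\cA$-MMP does not affect $\cX^0$, and we may assume that $\cA$ is nef.

Off their base locus, these sections define a morphism $q$ to $F$. As in Lemma \ref{delete}, for $A'\in|A|$ the set $\cU=q^{-1}(F\setminus A')$ is projective over an affine variety. The ring $\cO(\cU)$ is graded in non-negative degrees, with $\cO(\cU)_0=\cO(F\setminus A')$. The map $q$ is defined at a general point of each $F_i$, and $q(\cD_i)$ and $q(F_i)$ have the same closure.

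Suppose that $q(\cD_i)$ is a point $c$. Run an MMP over the ample model of $\cA$ to make $-\cD_i$ relatively nef. The new source maps birationally to $F$, so it equals $F$ by maximality, and $\cD_i$ is still a boundary divisor. Take $A'\not\ni c$. The fibre of $\cU\to\Spec\cO(\cU)$ over the fixed point $c$ is connected and meets both $F$ and $\cD_i$. So it contains a curve on which $\cD_i$ is positive, a contradiction.

Thus each boundary divisor dominates a curve $C\subset F$. Near a general point $c\in C$, the variety $\Spec\cO(U)$ is equivariantly the product of $\C^2$, with weights $(0,1)$, and a Du Val singularity. No exceptional curve over $c$ is pointwise fixed, since $F$ is the only fixed surface. So these curves form a chain starting at $c$, and the transversal weights at its fixed points are
$$(0,1),\ (-1,2),\ \dots,\ (-n,n+1).$$
The singularity is therefore $A_n$. In the coordinates $x,p_x$ at $c$, its functions are generated by $x$, $xp_x$ and $x^np_x^{n+1}$. Hence a function on $T^*F$ is regular along the boundary divisors of $X$ over $C$ exactly when it satisfies \eqref{defB} with $m_C=n+1$.
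\end{proof}

Call a pair $(F,\Delta)$, or a plane cycle, \emph{admissible} if $Y(F,\Delta)$ is a variety with a resolution and $T^*F$ is a chart of it. Note that $\cO(Y(F,\Delta))_1$ is the space of vector fields on $F$ tangent to $\Delta$.

\begin{lemma}\label{dP}
If $(F,\Delta)$ is admissible, then $F$ has no smooth rational curve of self-intersection $-k\le-2$.
\end{lemma}

\begin{proof}
Contract such a curve to a point $o$, and let $G$ be an affine neighbourhood of $o$. Then $T^*(G\setminus o)$ is a chart. Its affinization has an isolated singularity $\C^4/\mu_k$, which has no resolution \cite{V}. This contradicts Lemma \ref{dynkin}(c).
\end{proof}

Hence either $F=\bP^1\times\bP^1$, or $Y=Y(Z)$ for a plane cycle $Z$ with no three collinear points.

\subsection{Duality}
The dual cycle $Z^*$ is obtained by dualizing each point and curve of $Z$ and keeping the coefficients. The next lemma expresses the familiar relation between the Mukai flop and projective duality.

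\begin{lemma}\label{dual}
We have $Y(Z)\simeq Y(Z^*)$, compatibly with the gradings and the symplectic forms.
\end{lemma}

\begin{proof}
Functions of degree $k$ on the cotangent bundle of either plane are sections $g$ of $\cO(k,k)$ on the flag threefold. A component of $Z$ and its dual have the same Legendrian lift $\Lambda$. At the generic point of $\Lambda$ choose equations $x=s=0$, with $dx$ proportional to the contact form along $\Lambda$. Let $\nu_{\Lambda,n}$ be the monomial valuation with $\nu(x)=n+1$ and $\nu(s)=n$. It does not depend on the choices.

We claim that a component of coefficient $n$ imposes the condition $\nu_{\Lambda,n}(g)\ge nk$, which is symmetric. For a curve $x=0$ take $s=p_y/p_x$. The monomial $x^ip_x^jp_y^l$ gives $g=x^is^l$, and the inequality reads $(n+1)i\ge nj$. For the origin of coordinates $(r,r\theta)$ we trivialize by $p_\theta/r$ and take $x=r^2p_r/p_\theta$, $s=r$. The monomial $r^ip_r^jp_\theta^l$ gives $g=x^js^{i-j+l}$, and the inequality reads $ni\ge(n-1)j$. Both agree with \eqref{defB}.
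\end{proof}

\subsection{Reading off the diagram}\label{rules}
Let $(F,\Delta)$ be admissible. Resolving the rings \eqref{defB} over the complement of a finite subset of $F$ gives a chart. It carries two kinds of essential families.
\begin{itemize}
\item A curve $C$ gives a chain of $m_C-1$ families. The first consists of the affine lines in $T_c^*F$, for $c\in C$, parallel to the conormal direction.
\item A ruling $F\to\bP^1$ gives the family of sections of the conormal bundles of its fibres.
\end{itemize}
Curves of the two kinds meet over the points where a fibre crosses $C$. So they are joined by a bond whose multiplicity is at least the degree of $C$ on the fibres. Similarly, the families of two rulings meet over the points where their fibres are tangent.

For a plane cycle we apply this to both $Z$ and $Z^*$. A curve $C$ in $Z$ gives a node $u_C$, whose members lie over the points of $C$. A point $p$, or a curve $C$ which is not a line, gives a node $v_p$ or $v_C$. Its members lie over the lines through $p$, or over the tangents of $C$. A component of coefficient $n$ also has a \emph{tail}, a chain of $n-1$ nodes. The first of them is the divisor $\nu_{\Lambda,1}$, and it is attached to each of the nodes $u,v$ of that component.

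A $u$-curve and a $v$-curve meet when the point lies on the line, with a transversal crossing. Write $d$ and $d^*$ for the degree and class of a curve $C$ which is not a line. Counting incidences gives bonds of at least the following multiplicities, together with their duals.
$$\begin{array}{l|l}
u_C\text{ and }v_C&(d-2)(d^*-2)\\
u_C\text{ and }v_{C'},\ C'\ne C\text{ a curve}&d\,d'^*\\
u_C\text{ and }v_p&d-\operatorname{mult}_pC\\
u_l\text{ and }v_p,\ l\text{ a line},\ p\notin l&1
\end{array}$$
We denote the node of a point or a line by the same letter as the point or line.

\section{The list of surfaces}\label{enum}

By Proposition \ref{cone}, Section \ref{ham}, Theorem \ref{weight2} and Proposition \ref{orbifold}, it remains to prove the following.

\begin{proposition}
If $F$ is rational and $(F,\Delta)$ is admissible with no non-zero vector fields, then $Y(F,\Delta)$ is in List B.
\end{proposition}

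We use Lemma \ref{dynkin}(a) and the rules of \ref{rules} throughout.

\subsection{The quadric}
Let $F=\bP^1\times\bP^1$. If $\Delta$ consists of fibres, then $Y$ is a product and we get (B1). Any other curve in $\Delta$ is joined to both rulings. So there is only one such curve $C$, and its bidegree is $(1,1)$ or $(1,2)$, up to order.

Let $C$ be the diagonal. The fibres in $\Delta$ must cut out at least three points of $C$. Each ruling has at most three neighbours, and there is at most one branch node. So there are two fibres in one direction and one in the other, and $m_C=2$. The legs of the diagram have lengths $m_1-1$, $m_2-1$, $m_3+1$. This gives the first part of (B2).

Let $C$ be $x=y^2$. The diagram is a chain with a double bond, so $m_C=2$. Fibres are attached at the ends of this chain, and not at both ends. So $\Delta$ contains exactly one fibre, which is not invariant under the torus preserving $C$. For the fibre $y=1$ the diagram must be $F_4$. This gives the second part of (B2).

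From now on $Y=Y(Z)$. By \ref{rules}, $Z$ contains at most one curve which is not a line. If its degree is at least 3, then $(d-2)(d^*-2)\le3$. So up to duality it is a conic, a nodal cubic or a cuspidal cubic.

\subsection{Cubics}
The nodes $u,v$ of the cubic are joined. A tail would close a cycle, so the cubic has coefficient 1.

For a nodal cubic the bond $uv$ is double, so all other bonds at $u$ and $v$ are simple. The only possible point is the node. There is no line, because the dual quartic has no triple point. This is (B9).

For a cuspidal cubic $K$ there is no triple bond, so all points lie on $K$ and all lines lie on the dual curve. One of them is not fixed by the torus preserving $K$. By duality we may assume that it is a point $p$. The bond $pu$ is double, so the diagram is a chain and there is no other point. A line would have a simple bond with $v$, so it would be the flex tangent. But this line misses $p$ and would close a cycle. The tail of $p$ has length at most 1. This is (B10).

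\subsection{Conics}
Let $u,v$ be the nodes of the conic $Q$. A point on $Q$ has a simple bond with $u$, and a point off $Q$ has a double bond. Dually, tangents and secants have simple and double bonds with $v$. So $Z$ contains at most one point $p\notin Q$ and at most one secant $l$. Up to duality there are three cases.

\emph{Neither $p$ nor $l$ occurs.} Let $A\subset Q$ be the set of points of $Z$, and let $A'\subset Q$ be the set of points of contact of its tangents. Then $|A\cup A'|\ge3$, and by duality we may assume $|A'|\ge2$. As there are no cycles, $|A'\setminus\{a\}|\le1$ for each $a\in A$. This forces $A=\emptyset$. So $v$ is a branch node with three legs of tangents, $Q$ has no tail, and we get (B5).

\emph{Both $p$ and $l$ occur.} The nodes $u$ and $v$ lie in different components. So $Q$ has no tail, and every point of $Z$ lies on every line of $Z$. A point on $Q$ and a tangent cannot both occur, since the tangent would then equal $l$. By duality we may assume that no point lies on $Q$. The component of $v$ is a chain containing the double bond $lv$, so there is at most one tangent. This gives (B6) with $i>0$.

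\emph{Only $p$ occurs.} Suppose first that some tangent $T'$ misses $p$. Then $u,p,T',v$ is a path which starts with a double bond. It can be extended only at $v$, by one tangent through $p$ and its tail. This is (B7).

Otherwise all tangents pass through $p$. As there are no vector fields, $Z$ contains a point $q\in Q$ whose tangent misses $p$. The chain contains $p,u,q$, so $Q$ has no tail and no other points. If there is no tangent, $Z$ is dual to (B6) with $i=0$. If there is a tangent $T$, the chain contains $p,u,q,T,v$. A second tangent would close a cycle, and no tail can be added. This is (B8).

\subsection{Points and lines}
By Lemmas \ref{dP} and \ref{dual}, no three points of $Z$ are collinear and no three lines are concurrent. There cannot be five points. Indeed, take the pencil of conics through four of them and the pencil of lines through the fifth. A general member of either is tangent to two members of the other, which gives a bond of multiplicity 4.

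Suppose that there are four points, so that $F$ is the quintic del Pezzo surface. A line of $Z$ through at most one of them would be joined to at least four of the five rulings. So $\Delta$ is supported on the curves $E_{ij}$. If $E_{ij}$ has multiplicity $m>1$, it gives a node joined to the rulings $i$ and $j$, with a further chain of length $m-2$. Three edges $ij$ at one vertex would give the affine diagram $\widetilde E_6$. So the edges form disjoint paths, and the Dynkin condition on each path gives (B3).

When $Z$ has three points, the other contraction $F\to\bP^2$ gives another cycle with the same $Y$. We call it the quadratic transform of $Z$. By the cases already treated, we may assume:
\begin{itemize}
\item[$(\dagger)$] every cycle obtained from $Z$ by dualities and quadratic transforms consists of at most three points and at most three lines.
\end{itemize}

Suppose that $Z$ has $a$ points, $b$ lines and $e$ non-incident pairs. The non-incidence graph is a forest, so $e\le a+b-1$. The configuration depends on $2(a+b)-(ab-e)$ parameters, and its $PGL_3$-orbit has dimension 8. Hence
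$$8\le2(a+b)-ab+e\le8-(3-a)(3-b).$$
So the graph is a tree, and up to duality $a=3$. No line misses all three points, since its quadratic transform would be a conic. Dually, no point misses three lines. So the tree is a path $w_1,\dots,w_r$, where $r=5$ or $6$ and $w_1,w_3,w_5$ are the points. Denote the coefficients by $(n_1,\dots,n_r)$.

The quadratic transform keeps the lines $w_2,w_4$. Let a point have coefficient $n$, and let the line through the other two points have coefficient $k\ge0$. The transform replaces $(n,k)$ by $(k+1,n-1)$. The new graph is again a path with at most six vertices. Therefore $n_3=1$, and at most one of $n_1,n_5$ exceeds 1.

Let $r=5$. If $n_1$ or $n_5$ exceeds 1, the transform has $r=6$. Otherwise the Dynkin condition gives, up to symmetry, $(1,n_2,1,1,1)$ with $n_2\le3$.

Let $r=6$. By duality $n_4=1$, and at most one of $n_2,n_6$ exceeds 1. There is only one branch node, so up to symmetry $n_5=1$. The transform is
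$$(n_1,n_2,1,1,1,n_6)\longmapsto(n_1-1,1,n_2,1,1,n_6+1),$$
where an initial zero is omitted. If $n_2=1$, we repeat this, dualizing each time, and arrive at $(1,1,1,1,n)$.

If $n_2>1$, then $n_6=1$. Also $n_1=1$, because the third coefficient of a path with six vertices is 1. The transform of the dual cycle is $(n_2-1,2,1,1,1,1)$, and the same argument applied to it gives $n_2=2$. So the displayed transform is $(1,2,1,1,2)$.

In all cases we have reached (B4). This completes the proof of Theorem \ref{main}.\qed

\subsection{Remarks on List B}\label{remarks}
The entries (B1) have resolutions. So do the entries (B5): the orbifold is the symmetric square of an orbifold line, so $Y(Z)$ is the symmetric square of a Du Val singularity and is resolved by a Hilbert scheme. By Lemma \ref{dynkin}(c), admissibility is preserved when multiplicities are lowered. For the other entries we have not proved admissibility. Their diagrams suggest that (B2) consists of Slodowy slices in nilpotent cones, and that (B3) and (B4) are among the quiver varieties of \cite{LS}. These identifications are not used above.

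\end{document}
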